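# The three-dimensional Gross–Pitaevskii equation for attractive interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the time-dependent Gross–Pitaevskii equation in three dimensions without assuming that the interaction is repulsive or stable. The scattering length may be negative, and the derivation holds up to the blow-up time. For potentials without two-body bound states and away from resonances, we obtain a norm approximation of the wave function. For arbitrary bounded, radial, compactly supported potentials, we obtain convergence outside a polynomially small set of coupling constants. We also derive the focusing cubic Schrödinger equation for every scaling exponent $0<\beta<1$. A difference inequality in the number of excitations, resembling that of Mitrouskas and Pickl, replaces the usual energy estimates.

## 1. The problem and previous results

Let $V:\mathbb R^3\to\mathbb R$ be bounded, radial and compactly supported, and let $0<\beta\le1$. On $L^2_{\rm sym}(\mathbb R^{3N})$ consider
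$$H_N=\sum_j-\Delta_j+\sum_{i<j}v(x_i-x_j),\qquad v(x)=N^{3\beta-1}V(N^\beta x).$$
The case $\beta=1$ is the Gross–Pitaevskii regime. A condensate is expected to evolve by
$$i\partial_t\varphi=-\Delta\varphi+b|\varphi|^2\varphi,\qquad b=\begin{cases}\int V,&\beta<1,\\ 8\pi\mathfrak a(V),&\beta=1.\end{cases}\tag{1}$$

To define the scattering length $\mathfrak a$, call $V$ *nonresonant* if
$$F+(8\pi|x|)^{-1}*(VF)=1$$
has a unique bounded solution $F_V$. Then $(-2\Delta+V)F_V=0$, and $8\pi\mathfrak a(V)=\int VF_V$. The integral operator is compact, so $\lambda V$ is nonresonant for all $\lambda$ outside a discrete set.

The best previous results known to me are the following.

* **Repulsive potentials.** For $V\ge0$, equation (1) was derived by Erdős, Schlein and Yau [1]; see also [2, 3]. Norm approximations were proved for $\beta<1$ in [4], and for $\beta=1$ by Caraci, Oldenburg and Schlein [5]. The latter use correlated initial data and leave open whether a rate can be obtained for uncorrelated data.
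* **Sign-changing potentials, $\beta=1$.** Jeblick and Pickl [6] allow a repulsive core with a small attractive part. Their assumptions imply $H_N\ge0$ and $\mathfrak a\ge0$.
* **Attractive potentials.** In three dimensions, (1) was derived for $\beta<1/6$ by Pickl [7] and for $\beta<1/3$ through work of Nam–Napiórkowski and Chong [8, 9]. Chong also gives a Fock-space approximation for $\beta<1/2$ and small data. Dilute focusing gases have been treated in one and two dimensions [10, 11, 12]. The three-dimensional problem is raised in [10].

The obstacle is instability. If $\beta=1$ and $0\not\equiv V\le0$, then $\inf\operatorname{spec}H_N\le-cN^4$ for large $N$. Energy conservation therefore gives no useful control.

## 2. Results

Let $\mathcal F$ be the bosonic Fock space over $L^2(\mathbb R^3)$, with vacuum $\Omega$, number operator $\mathcal N$ and kinetic energy $\mathcal K$. For a symmetric function $F$ of $n$ points, set
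$$S(F)=\frac1{n!}\int F(x_1,\dots,x_n)\,a^*_{x_1}\cdots a^*_{x_n}.$$
For normalized $\varphi$, factor $\mathcal F=\mathcal F(\mathbb C\varphi)\otimes\mathcal F(\varphi^\perp)$. The excitation map of [13] is the isometry
$$\mathcal U_\varphi:\ \sum_j\varphi^{\otimes(N-j)}\otimes\eta^{(j)}\mapsto\bigoplus_j\eta^{(j)}.$$

Fix a normalized $\varphi_0\in H^6(\mathbb R^3)$. Let $\varphi_t$ solve (1), and let $T$ be any time smaller than its lifespan. By *product data* we mean $\Psi_{N,0}=\varphi_{N,0}^{\otimes N}$ with $\|\varphi_{N,0}\|_2=1$ and $\|\varphi_{N,0}-\varphi_0\|_{H^6}=O(N^{-1/2})$. Let $\gamma_N(t)$ be the one-particle density matrix of $\Psi_N(t)=e^{-itH_N}\Psi_{N,0}$, with trace one.

Let $X=\{x_1+x_2+x_3=0\}\cong\mathbb R^6$. We identify functions on $X$ with translation-invariant functions of three points. We use the following few-body condition.

**(H)** (i) $-2\Delta+(1+\eta)V\ge0$ for some $\eta>0$. (ii) The equation $(-\Delta+\sum_{i<j\le3}V(x_i-x_j))u=0$ has no nonzero symmetric solution in $\dot H^1(X)$.

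Part (i) implies nonresonance, because a bounded solution of the homogeneous integral equation lies in $\dot H^1$ and has zero energy.

**Theorem 1.** *Assume either that $\beta<1$ and $V$ is arbitrary, or that $\beta=1$ and (H) holds. There is $\alpha=\alpha(\beta)>0$ such that, for product data,*
$$\sup_{0\le t\le T}\operatorname{Tr}\big|\gamma_N(t)-|\varphi_t\rangle\langle\varphi_t|\big|\le CN^{-\alpha}.$$
*Moreover, for large $N$ and suitable real phases $\vartheta_N(t)$,*
$$\sup_{0\le t\le T}\big\|\mathcal U_{\varphi_N(t)}\Psi_N(t)-e^{i\vartheta_N(t)}\Xi_t\big\|\le CN^{-\alpha}.$$
*Here $\varphi_N$ solves the Hartree equation (5), and $\Xi_t$ is the $N$-independent quasi-free state obtained by normalizing (25).*

Let $\lambda_*=\sup\{\lambda>0:-2\Delta+\lambda V\ge0\}$. Lemma 5 shows that $\lambda V$ satisfies (H) for every $0<\lambda<2\lambda_*/3$, and for all $\lambda\in(0,\lambda_*)$ outside a discrete set. For example, the attractive well $-V_0\mathbf 1_{|x|<1}$ has $\mathfrak a<0$ for $0<V_0<\pi^2/2$. It is covered for every $V_0<\pi^2/3$, and for all but a discrete set of $V_0<\pi^2/2$.

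The second theorem allows two-body bound states.

**Theorem 2.** *Let $\beta=1$ and let $V$ be arbitrary. Let $\mathcal I\subset(0,\infty)$ be a compact interval on which $\lambda V$ is nonresonant and the corresponding solutions $\varphi^\lambda$ of (1) exist beyond time $T$. There is an absolute $\alpha>0$ such that, for product data independent of $\lambda$,*
$$\int_{\mathcal I}\ \sup_{0\le t\le T}\operatorname{Tr}\big|\gamma_N^\lambda(t)-|\varphi^\lambda_t\rangle\langle\varphi^\lambda_t|\big|\,d\lambda\le CN^{-\alpha}.$$

**Corollary 3.** *The density-matrix convergence in both theorems holds, without a rate, for all normalized initial data such that $\{\mathcal U_{\varphi_0}\Psi_{N,0}\}_N$ is relatively compact in $\mathcal F$.*

Theorem 1 also gives a rate for uncorrelated data when $V\ge0$, which is the question raised in [5]. The exponent $\alpha$ is small and has not been optimized. Theorem 2 does not assert convergence at each individual coupling.

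### Method

Mitrouskas and Pickl [14] use the fact that the Hamiltonian changes the number of excitations by at most two. They derive a difference inequality for the sector norms, valid in a window where the higher-order terms are perturbative. This gives exponential decay, so the state can be cut at the edge of the window at exponentially small cost.

We prove a similar decay for a formal solution of the time-dependent equation, and cut it at $(\log N)^2$ excitations. The truncated vector solves the Schrödinger equation up to an error that is small in $L^2$. For Theorem 1, only unitarity of the true dynamics is then needed.

The formal solution combines the exponential ansatz of Coester and Kümmel [15], Jastrow factors expanded in connected graphs, and a pair kernel as in [16]. Truncations of the excitation number were used for focusing problems in [10, 11]. Exponential bounds for mean-field dynamics appear in [17]. Theorem 2 also uses a time-dependent form of spectral averaging; compare [18].

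### Conventions

Throughout, $N$ is large and estimates are uniform for $t\in[0,T]$. Put $\nu=\min(\beta,1-\beta)$ if $\beta<1$, and $\nu=1/2$ if $\beta=1$. Set
$$\ell=N^{-\delta},\qquad s=N^{-1/4},\qquad M=\lceil(\log N)^2\rceil .$$
We write $A\lesssim B$ for $A\le CB$. We write $A\preceq B$ for $A\lesssim\ell^{-C_0}B$, with an absolute exponent $C_0$ independent of $\delta$. Only finitely many such exponents occur. We fix $\delta>0$ so small that $\ell^{-C_0}N^{-\min(\nu,1/400)}\le\ell$ for all of them.

A subscript $ij$ denotes evaluation at $x_i-x_j$. Kernels of two variables are identified with operators. We fix a smooth radial cutoff $\chi$, equal to $1$ on the unit ball and $0$ outside the ball of radius $2$.

## 3. One-, two- and three-body input

### 3.1 Scattering and the condensate

Let $\kappa=N^{\beta-1}$ and define
$$g(x)=\big(F_{\kappa V}(N^\beta x)-1\big)\chi(x/\ell),\qquad f=1+g,\qquad w_N=Nvf,\qquad b_N=\int w_N.$$
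The functions $F_{\kappa V}$ are real, radial and uniformly bounded. For $\beta<1$ this follows from the Neumann series, which also gives $b_N=b+O(\kappa)$. For $\beta=1$ we have $b_N=b$.

The radial equation gives $|\nabla^j(F_{\kappa V}-1)|\lesssim\kappa(1+|x|)^{-1-j}$ for $j\le2$. Hence
$$|\nabla^jg(x)|\lesssim N^{-1}(|x|+N^{-1})^{-1-j}\quad(j\le2),\qquad\|v\|_p\lesssim N^{2-3/p}\quad(1\le p\le\infty).\tag{2}$$
In particular, $g$ is bounded and
$$\|g\|_2+\||x|\nabla g\|_2\lesssim N^{-1}\ell^{1/2},\qquad\|\nabla g\|_2\lesssim N^{-1/2},\qquad\|g^2\|_2\lesssim N^{-3/2}.\tag{3}$$
Beyond the range of $v$ we have $g=-b_N\chi(x/\ell)/(8\pi N|x|)$. Therefore
$$(-2\Delta+v)f=N^{-1}b_NU_\ell,\qquad U_\ell=\ell^{-3}U(\cdot/\ell).\tag{4}$$
Here $U=(4\pi)^{-1}\Delta(\chi/|x|)$ for $x\ne0$. It is smooth, supported in $1\le|x|\le2$, and has integral one.

Let $\varphi_N$ solve
$$i\partial_t\varphi_N=-\Delta\varphi_N+(w_N*|\varphi_N|^2)\varphi_N,\qquad\varphi_N(0)=\varphi_{N,0}.\tag{5}$$
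Since $\|w_N\|_1\lesssim1$, the nonlinearity is locally Lipschitz on $H^2$, uniformly in $N$. Its $H^6$ norm is $\lesssim\|\varphi_N\|_{H^2}^2\|\varphi_N\|_{H^6}$. Also $\|w_N*|\varphi|^2-b|\varphi|^2\|_{H^2}\lesssim N^{-\nu}$. Gronwall's inequality and continuation give existence on $[0,T]$, with $\|\varphi_N\|_2=1$ and
$$\|\varphi_N-\varphi\|_{H^2}\lesssim N^{-\nu},\qquad\|\varphi_N\|_{H^6}+\|\partial_t\varphi_N\|_{H^4}\lesssim1.\tag{6}$$
Put $\psi=\sqrt N\varphi_N$ and $Q=(vf*|\psi|^2)\psi$, so that $i\partial_t\psi=-\Delta\psi+Q$.

### 3.2 The pair kernel

Let $A_0=2b|\varphi|^2$ and $K_0=b\varphi^2$ act by multiplication. Put $\mathfrak h=-\Delta+A_0$ and
$$K_\ell(x,y)=bU_\ell(x-y)\,\varphi\big(\tfrac{x+y}2\big)^2.$$
For $K=K_0$ or $K=K_\ell$, consider the following equation in Duhamel form:
$$i\partial_tk=\mathfrak hk+k\mathfrak h+K+k\overline Kk,\qquad k(0)=0.\tag{7}$$
Denote the solution by $k$ when $K=K_0$, and by $r$ when $K=K_\ell$.

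**Lemma 4.** *Both solutions exist on $[0,T]$ and are symmetric kernels. For some $\theta<1$,*
$$\|k\|_{\rm op},\|r\|_{\rm op}\le\theta,\qquad\|k\|_{H^{1/4}}\lesssim1,\qquad\|r-k\|_2\lesssim\ell^{1/4},\qquad\|r\|_{H^6}+\|\partial_tr\|_{H^4}\preceq1.$$

*Proof.* The free Duhamel integral of $K_\ell$ has Fourier transform
$$-ib\,\widehat U\big(\ell\tfrac{p-q}2\big)\int_0^te^{-i(t-t')(p^2+q^2)}\,\widehat{\varphi_{t'}^2}(p+q)\,dt'.$$
For $K_0$, replace $\widehat U$ by $1$. Integration by parts in time bounds the integral by $m(p+q)/(1+p^2+q^2)$, with $\|m\|_2\lesssim1$. So both Duhamel terms are bounded in $H^{1/4}(\mathbb R^6)$. They differ by $O(\ell^{1/2})$ in $L^2$, because $|\widehat U(p)-1|\lesssim\min(1,|p|)$.

The operators $K$ are uniformly bounded. On symmetric kernels, the $H^j$ norm is equivalent to $\|\langle\nabla\rangle^jk\|_{\rm HS}$. Hence
$$\|A_0k+kA_0+k\overline Kk\|_{H^j}\lesssim(1+\|k\|_{\rm op})\|k\|_{H^j},\qquad0\le j\le6.\tag{8}$$
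A contraction argument gives local solutions in $H^{1/4}$.

For either solution, let $Y$ be the invertible propagator defined by $\partial_tY=i(\mathfrak h+\overline Kk)Y$ and $Y(0)=1$. Then $i\partial_t(kY)=\mathfrak hkY+KY$. Since $K^*=\overline K$, differentiation in the interaction picture gives $Y^*(1-k^*k)Y=1$. Thus $\|k\|_{\rm op}\le1$. This gives $\|Y\|\le e^{Ct}$, and then $1-k^*k\ge e^{-2Ct}$. Now (8) and Gronwall's inequality give existence on $[0,T]$ and the Sobolev bounds, using $\|K_\ell\|_{H^6}\preceq1$.

Finally, $\|K_\ell-K_0\|_{H^1\to L^2}\lesssim\ell$. Interpolation gives $\|(\overline K_\ell-\overline K_0)k\|_{\rm HS}\lesssim\ell^{1/4}$. Gronwall's inequality for $r-k$ completes the proof. ∎

### 3.3 The three-body correction

Define a bounded self-adjoint operator $\mathcal A$ on the symmetric subspace of $\dot H^1(X)$ by
$$\langle\nabla u,\nabla\mathcal Au\rangle=\int_X\sum_{i<j}V_{ij}|u|^2.$$
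It is bounded by Hardy's inequality in each pair variable. Let $\mathcal A_N$ be the same operator with $v$ in place of $V$. By dilation, $\mathcal A_N$ is unitarily equivalent to $\kappa\mathcal A$.

**Lemma 5.** *Under (H), $1+\mathcal A$ is invertible. The potential $\lambda V$ satisfies (H) for all $0<\lambda<2\lambda_*/3$, and for all but a discrete set of $\lambda\in(0,\lambda_*)$.*

*Proof.* Assume (H)(i). For any $\eta'>0$ there is a logarithmic cutoff $0\le\zeta\le1$ that equals one on $\operatorname{supp}V$, is supported in some ball $|x|\le R$, and satisfies $|\nabla\zeta|\le\eta'/|x|$. Applying (H)(i) to $\zeta u$ and using Hardy's inequality gives
$$\int_{\mathbb R^3}V|u|^2\ge-\frac2{1+\eta}\int_{|x|\le R}|\nabla u|^2-C\eta'\int_{\mathbb R^3}|\nabla u|^2.$$
Use this in the variable $x=x_i-x_j$ whenever the third point is farther than $10R$ from $(x_i+x_j)/2$. The three resulting regions with $|x|\le R$ are disjoint, and $2|\nabla_xu|^2\le|\nabla_Xu|^2$. The remaining potential terms are supported in a ball $B\subset X$. For small $\eta'$ we obtain
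$$\langle u,(1+\mathcal A)u\rangle_{\dot H^1}\ge c\|\nabla u\|^2-C\|u\|_{L^2(B)}^2.$$
By Rellich's theorem, the essential spectrum of $1+\mathcal A$ lies in $(0,\infty)$. Condition (H)(ii) says that its kernel is trivial, so it is invertible.

Applied to $\lambda V$, the same argument shows that $-1/\lambda\notin\operatorname{spec}_{\rm ess}\mathcal A$ for $0<\lambda<\lambda_*$. This proves discreteness. Finally,
$$\sum_{i<j}\tfrac12|(\nabla_i-\nabla_j)u|^2=\tfrac32|\nabla u|^2$$
gives $\mathcal A\ge-3/(2\lambda_*)$. ∎

Define the three-body source
$$G=-2\sum_{i=1}^3\nabla g(x_i-x_j)\cdot\nabla g(x_i-x_l)\,f_{jl},\qquad\{i,j,l\}=\{1,2,3\}.$$
Let $d_-$ and $d_+$ be the smallest and largest pair distances, each increased by $1/N$. Then
$$|G|\lesssim N^{-2}d_-^{-1}d_+^{-3}.\tag{9}$$
Indeed, suppose $|x_1-x_2|$ is smallest. The term $i=3$ is $O(N^{-2}d_+^{-4})$. The other two terms sum to
$$-2(\nabla g)_{12}\cdot\big[(\nabla g)_{13}f_{23}-(\nabla g)_{23}f_{13}\big].$$
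The distance from $x_3$ to the segment $[x_1,x_2]$ is comparable to the largest pair distance. By (2), the bracket is therefore $O(|x_1-x_2|N^{-1}d_+^{-3})$.

By (9), $\int_{R\le d_+\le2R}|G|^2\lesssim N^{-4}R^{-2}$. Writing $y$ for the variable in $X$, we get
$$\|G\|_2\lesssim N^{-1},\qquad\|G\mathbf 1_{|y|>s}\|_2\lesssim N^{-2}s^{-1},\qquad\||y|G\|_2\lesssim N^{-2}\sqrt{\log N}.$$
By Hardy's inequality, $G^\flat=(-\Delta)^{-1}(G\mathbf 1_{|y|\le s})$ satisfies $\|\nabla G^\flat\|_2\lesssim N^{-2}\sqrt{\log N}$. For $\varepsilon\ge0$, put
$$u_0=-(1-i\varepsilon+\mathcal A_N)^{-1}G^\flat,\qquad\Lambda=N^2\|\nabla u_0\|_2.$$
Call $\varepsilon$ *admissible* if the inverse exists, $\Lambda\le N^{1/50}$, and $\varepsilon(1+\Lambda)\le N^{-1/400}$.

**Lemma 6.** *Under the assumptions of Theorem 1, $\varepsilon=0$ is admissible. Under those of Theorem 2, $\varepsilon=N^{-1/60}$ is admissible for all $\lambda\in\mathcal I$ outside a set of measure $O(N^{-1/200})$.*

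*Proof.* In the first case $(1+\kappa\mathcal A)^{-1}$ is uniformly bounded, by Lemma 5 or because $\kappa\to0$.

In the second case $\Lambda\lesssim\varepsilon^{-1}\sqrt{\log N}$ for every $\lambda$. Moreover,
$$\sup_{z\in\mathbb R}\int_{\mathcal I}\frac{\varepsilon^2\,d\lambda}{(1+\lambda z)^2+\varepsilon^2}\lesssim\varepsilon.$$
The function $\partial_\lambda g$ also satisfies (2), so the proof of (9) applies to $\partial_\lambda G$. Thus $N^2G^\flat$ is Lipschitz in $\lambda$ with values in $\dot H^1$, with constant $O(\sqrt{\log N})$.

Divide $\mathcal I$ into intervals of length about $\varepsilon^{1/3}$ and freeze $G^\flat$ on each. The spectral theorem gives
$$\int_{\mathcal I}(\varepsilon\Lambda)^2\,d\lambda\lesssim(\varepsilon^{-1/3}\varepsilon+\varepsilon^{2/3})\log N.$$
Chebyshev's inequality finishes the proof, since $1/90-1/200>1/200$. ∎

From now on $\varepsilon$ is admissible. Set $u=\chi(y/s)u_0$ and $h_3=-\Delta+\sum_{i<j\le3}v_{ij}$. Commuting the cutoff through $\Delta$ and using Hardy's inequality gives
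$$h_3u+G=e-i\varepsilon\Delta u,\tag{10}$$
where
$$\|e\|_2\lesssim N^{-7/4+1/50},\quad\|\nabla u\|_2\lesssim N^{-2+1/50},\quad\|u\|_2\lesssim N^{-2-1/5},\quad\varepsilon\|\Delta u\|_2\lesssim N^{-1-1/400}.\tag{11}$$
For the last bound, use (10) and $\|v_{ij}u\|_2\lesssim\|v\|_3\|\nabla u\|_2$ to get $\|\Delta u\|_2\lesssim N^{-1}(1+\Lambda)$.

## 4. A formal solution

### 4.1 The ansatz

A *graph* on $\{1,\dots,n\}$ consists of a set of pairs, called $g$-edges, and a set of disjoint pairs, called $r$-edges. A pair may be of both types. The weight of a graph is the product of

* $g_{ij}$ over the $g$-edges,
* $r(x_i,x_j)$ over the $r$-edges,
* $\psi(x_i)$ over the vertices not covered by an $r$-edge.

For $n\le5$, let $\tau_n$ be the sum of the weights of all connected graphs. Put $\tau_n=0$ for $n>5$. Thus $\tau_1=\psi$ and
$$\tau_2=r+g_{12}\Phi,\qquad\Phi=\psi\otimes\psi+r.$$
For a triple $I\subset\{1,2,3,4\}$ with remaining index $m$, put
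$$Y_I=\sum_{i\in I}\tau_2(x_i,x_m)\prod_{j\in I\setminus\{i\}}\psi(x_j).$$
Define $\sigma_3=u\psi^{\otimes3}$, $\sigma_4=\sum_Iu(x_I)Y_I$, and $\sigma_n=0$ otherwise. Finally, set
$$\omega_n=\tau_n+\sigma_n,\qquad\xi=\exp\Big(\sum_{n=2}^5S(\omega_n)\Big)\Omega.$$
The kernels belong to $C_tH^2\cap C^1_tL^2$. The series $\xi$ need not converge in $\mathcal F$. Each component $\xi^{(n)}$ is a finite sum, and identities involving $\xi$ are meant componentwise.

### 4.2 The residual

Let $W=\exp(a^*(\psi)-a(\psi))$. Let $\mathbb H$ be the Fock-space Hamiltonian with the fixed potential $v$. Then $W^*(\mathbb H-i\partial_t)W=\mathcal L-i\partial_t$, where, up to a scalar,
$$\mathcal L=\mathcal K-a^*(Q)-a(Q)+\frac12\iint v(x-y)(a_x^*+\overline{\psi(x)})(a_y^*+\overline{\psi(y)})(a_x+\psi(x))(a_y+\psi(y)).$$
Define
$$P_n=\sum_{\substack{I\sqcup J=\{1,\dots,n\}\\1\in I,\ 2\in J}}\omega_{|I|}(x_I)\,\omega_{|J|}(x_J),\qquad B_n=\omega_n+P_n.$$
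Write $B_n^{ij}$ when $i,j$ play the roles of $1,2$. The commutation relations give
$$(a_x+\psi(x))\xi=\sum_{n\ge1}S(\omega_n(x,\cdot))\xi,$$
$$(a_x+\psi(x))(a_y+\psi(y))\xi=\sum_{n\ge2}S(B_n(x,y,\cdot))\xi.$$
Consequently, for a complex scalar $R_0(t)$,
$$(\mathcal L-i\partial_t-R_0)\xi=\sum_{n=1}^{10}S(R_n)\xi,\tag{12}$$
where
$$R_n=Z_n-i\partial_t\omega_n-\int\overline{Q(x)}\,\omega_{n+1}(x,\cdot)\,dx+n\operatorname{Sym}\mathcal C_1B_{n+1}+\mathcal C_2B_{n+2}.\tag{13}$$
Here $\operatorname{Sym}$ averages over permutations, and
$$Z_n=-\Delta\omega_n+\sum_{i<j}v_{ij}B_n^{ij},$$
$$(\mathcal C_1B)(x,\cdot)=\int v(x-y)\overline{\psi(y)}B(x,y,\cdot)\,dy,$$
$$\mathcal C_2B=\frac12\iint v(x-y)\overline{\psi(x)\psi(y)}B(x,y,\cdot)\,dx\,dy.$$

**Proposition 7.** *Let $D=-i\varepsilon(\Delta u)\psi^{\otimes3}$. Then $\|R_n\|_2\lesssim\ell^{1/4}$ for $n\ge1$, $n\ne3$, and $\|R_3-D\|_2\lesssim\ell^{1/4}$.*

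The proof occupies the rest of this section.

### 4.3 Bounds for graphs

Write $|\!|\!|F|\!|\!|=\|F\|_2+\max_j\sup_{x_j}\|F\|_{L^2(\text{other variables})}$.

By Lemma 4 and Sobolev embedding, the kernels $r$, $\nabla r$, $\nabla^2r$ and $\partial_tr$ have norm $\preceq1$ in each of $L^\infty$, $L^2$, $L^\infty_xL^2_y$ and $L^2_xL^\infty_y$. The corresponding derivatives of $\psi$ are $O(\sqrt N)$ in $L^2\cap L^\infty$.

**The tree bound.** Consider a connected graph with $p$ $r$-edges, and choose a spanning tree. We allow the above derivatives on the factors $r$ and $\psi$. We also allow each $g$-edge in the tree to carry an arbitrary function $g_e$ in place of $g$. Then
$$|\!|\!|\text{weight}|\!|\!|\preceq N^{n/2-p}\prod_{g\text{-edges }e\text{ in the tree}}\|g_e\|_2.\tag{14}$$
To prove this, bound all factors outside the tree by their suprema and integrate the leaves one at a time. For the full $L^2$ norm, retain one factor $\psi$ or $r$ for the last integration. If that factor is an $r$-edge outside the tree, use its $L^2_xL^\infty_y$ norm.

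The same proof bounds the $L^2$ norm of the restriction to $x_1-x_2=h$, uniformly in $h$. In that case one uses a spanning tree of the graph with vertices $1$ and $2$ merged. Fixed translations of the arguments do not affect the proof.

By (3) and (14), a connected graph has size $\preceq N^{1-n/2}$. Relative to this bound:

* a factor $\nabla g$ in the tree loses $N^{1/2}$;
* a factor $g^2$ in the tree gains $N^{-1/2}$;
* an $r$-edge outside the tree gains $N^{-1}$.

Together with (11), this gives
$$|\!|\!|\omega_n|\!|\!|+\|\partial_t\omega_n\|_2\preceq N^{1-n/2},\qquad\|\nabla\omega_n\|_2\preceq N^{3/2-n/2}.\tag{15}$$
For $\sigma_n$, the same bounds hold with an extra factor $N^{-1/5}$. From $\omega_2=r+g_{12}\Phi$ we also get two bounds with no loss in $\ell$:
$$\|\omega_2-k\|_2\lesssim\ell^{1/4},\qquad\|\nabla\omega_2\|_2\lesssim N^{1/2}.\tag{16}$$

Write $P_n=P_n^\tau+P_n^\sigma$, where $P_n^\tau$ contains only factors $\tau$. Let $B|_h$ denote the restriction to $x_1-x_2=h$. Then
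$$\sup_h\|P_n|_h\|_2\preceq N^{2-n/2},\qquad\sup_h\|P^\sigma_n|_h\|_2\preceq N^{2-n/2-1/5}.\tag{17}$$
Set $\|B\|_*=\int|v(h)|\,\|B|_h\|_2\,dh$. The inequalities of Minkowski, Cauchy–Schwarz and Sobolev give
$$\|\mathcal C_1B\|_2\lesssim\sqrt N\|B\|_*,\qquad\|\mathcal C_2B\|_2\lesssim N\|B\|_*,\qquad\|B\|_*\lesssim\|v\|_{6/5}\|\nabla B\|_2.\tag{18}$$
Since $\|v\|_1\lesssim N^{-1}$ and $\|v\|_{6/5}\lesssim N^{-1/2}$, we conclude that $\|B_n\|_*\preceq N^{1-n/2}$.

For $2\le n\le5$, let $\tau_n'$ be the sum over connected graphs without the $g$-edge $\{1,2\}$. Deleting this edge from a connected graph leaves either a connected graph or two components separating $1$ and $2$. Hence
$$\tau_n=\tau_n'+g_{12}(\tau_n'+P_n^\tau),\qquad\tau_n+P_n^\tau=f_{12}(\tau_n'+P_n^\tau).\tag{19}$$

### 4.4 Degrees $n\ge3$

By (15) and (18), all terms of (13) except $Z_n$ are $\preceq N^{1-n/2}\le N^{-1/2}$. For $n\ge6$, (17) gives
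$$\|Z_n\|_2\preceq\|v\|_2N^{2-n/2}\lesssim N^{-1/2}.$$
For $n=3,4,5$, split $Z_n=Z_n^\tau+Z_n^\sigma$, where $Z_n^\tau$ contains only factors $\tau$.

**The part $Z_n^\tau$.** Expand $\Delta\tau_n$ by the product rule. There are four kinds of terms.

*(a) Both derivatives fall on the same $g$-edge.* By (19) and (4), these terms combine with the potential terms. The effect is to replace that edge by $N^{-1}b_NU_\ell$. Choosing a tree containing it gives the bound $\preceq N^{1-n/2}$.

*(b) Both derivatives fall on a factor $r$ or $\psi$.* These terms are $\preceq N^{1-n/2}$.

*(c) One derivative falls on a $g$-edge and the other on $r$ or $\psi$.* These terms are $\preceq N^{3/2-n/2}$, which suffices for $n\ge4$.

For $n=3$, fix the set of $g$-edges and let the differentiated edge be $\{1,2\}$. Let $\Phi'$ be the sum of the $r,\psi$ factors over all choices of $r$-edges that make the graph connected. This function is symmetric in $x_1,x_2$. Therefore, with $h=x_1-x_2$,
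$$(\nabla_1-\nabla_2)\Phi'=\int_0^1\big[(h\cdot\nabla_1)(\nabla_1-\nabla_2)\Phi'\big](x_2+t'h,x_2,x_3)\,dt'.$$
The differentiated edge thus contributes $|h||\nabla g(h)|$, which has $L^2$ norm $O(N^{-1})$. For fixed $h$, the other factors have norm $\preceq N^{1/2}$, by the restricted form of (14). The total is $\preceq N^{-1/2}$.

*(d) The derivatives fall on two $g$-edges with a common vertex.* Choose a tree containing both. These terms are $\preceq N^{2-n/2}$, which suffices for $n=5$.

For $n=3$, the graphs without $r$-edges sum to $G\psi^{\otimes3}$. The others gain $N^{-1}$.

For $n=4$, let $I$ be the triple spanned by the two differentiated edges, and let $m$ be the fourth vertex. A graph with an $r$-edge inside $I$ gains $N^{-1}$. A graph in which $m$ is joined to two distinct vertices of $I$ gains at least $N^{-1/2}$. Indeed, either an $r$-edge can be left outside the tree, or we can use $2|g_{im}g_{jm}|\le g_{im}^2+g_{jm}^2$. The remaining graphs sum exactly to $G(x_I)Y_I$.

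We have shown that
$$\|Z_3^\tau-G\psi^{\otimes3}\|_2+\Big\|Z_4^\tau-\sum_IG(x_I)Y_I\Big\|_2+\|Z_5^\tau\|_2\preceq N^{-1/2}.\tag{20}$$

**The part $Z_n^\sigma$.** For $n=5$, (17) gives $\|Z_5^\sigma\|_2\preceq N^{-1/5}$. For $n=3$,
$$Z_3^\sigma=(h_3u)\psi^{\otimes3}+O_{L^2}\big(N^{3/2}\|u\|_{H^1}\big).$$
By (10), (11) and (20), $\|Z_3-D\|_2\preceq N^{-1/5}$.

For $n=4$, the terms $P_4^\sigma$ contribute $\sum_I\sum_{i\in I}v_{im}u(x_I)\psi^{\otimes4}$. Consider $I=\{1,2,3\}$ and $i=1$, and write $\psi_j=\psi(x_j)$. The corresponding part of $Z_4^\sigma$ equals
$$\begin{aligned}&(h_3u)\,\omega_2(x_1,x_4)\psi_2\psi_3+u\,Z_2(x_1,x_4)\psi_2\psi_3+(v_{24}+v_{34})\,u\,\omega_2(x_1,x_4)\psi_2\psi_3\\&\qquad-2\nabla u\cdot\nabla\big(\omega_2(x_1,x_4)\psi_2\psi_3\big)-u\,\omega_2(x_1,x_4)\Delta(\psi_2\psi_3).\end{aligned}$$
Every term except the first is $\preceq N^{3/2}\|u\|_{H^1}$. For the last two this follows from (15). For the second, (4) gives
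$$Z_2=N^{-1}b_N(U_\ell)_{12}\Phi-2(\nabla g)_{12}\cdot(\nabla_1-\nabla_2)\Phi-g_{12}\Delta\Phi-\Delta r,\tag{21}$$
so $\|Z_2\|_2\preceq N^{1/2}$. For the third, use $|\omega_2(x_1,x_4)|\preceq1+|x_1-x_4|^{-1}$, Hardy's inequality in $x_1$, and $\|v\|_2\lesssim N^{1/2}$.

The first terms combine with (20) to give $\sum_I(h_3u+G)(x_I)Y_I$. By (10) and (11), its norm is
$$\preceq N\big(\|e\|_2+\varepsilon\|\Delta u\|_2\big)\lesssim N^{-1/400}.$$
This proves Proposition 7 for $n\ge3$.

### 4.5 Degrees one and two

Write $B_n=f_{12}P_n+E_n$. By (19),
$$E_n=f_{12}\tau_n'+\sigma_n-g_{12}P_n^\sigma\qquad(2\le n\le4).$$
For a graph in $\tau_n'$, choose a spanning tree containing all its $r$-edges. Merging vertices $1$ and $2$ creates exactly one cycle in this tree.

If the cycle contains an $r$-edge, remove that edge from the tree. The restricted $L^2$ norm is then $\preceq N^{1-n/2}$. Otherwise the cycle contains two $g$-edges, and $2|gg'|\le g^2+g'^2$ gives the bound $\preceq N^{3/2-n/2}$. Combining this with (15), (17) and (18), we get
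$$\|E_2\|_*\preceq N^{-1},\qquad\|E_n\|_*\preceq N^{1-n/2-1/5}\quad(n=3,4).\tag{22}$$

**Degree one.** We have
$$Z_1-i\partial_t\psi=-Q,\qquad\mathcal C_1(f_{12}P_2)=Q,\qquad\mathcal C_2(f_{12}P_3)=\int\overline{Q(x)}\,\omega_2(x,\cdot)\,dx.$$
Hence $R_1=\mathcal C_1E_2+\mathcal C_2E_3$. The first term is $\preceq N^{-1/2}$. The second has three parts.

* For a graph in $\tau_3'$ with an $r$-edge, that edge lies on the cycle above. Its $\|\cdot\|_*$ norm is $\preceq N^{-3/2}$, so it contributes $\preceq N^{-1/2}$.
* The only other graph is $g_{13}g_{23}\psi^{\otimes3}$. Its contribution is pointwise $\lesssim N^2\|v\|_1\|g\|_2^2|\psi(x_3)|$, and so has norm $\lesssim N^{-1/2}$.
* For $\sigma_3$, the support of $u$ and Sobolev's inequality give
$$\|\mathcal C_2\sigma_3\|_2\lesssim N^{5/2}\int_X|v_{12}u|\lesssim N^{5/2}\|v\|_{6/5}\,s^{3/2}\|\nabla u\|_2\lesssim N^{-3/8+1/50}.$$

Thus $\|R_1\|_2\preceq N^{-1/5}$.

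**Degree two.** By (18) and (22), the terms $E_3$ and $E_4$ contribute $\preceq N^{-1/5}$. Define
$$A_N\eta=(w_N*|\varphi_N|^2)\eta+\varphi_N\,w_N*(\overline{\varphi_N}\eta),\qquad K_N(x,y)=w_N(x-y)\varphi_N(x)\varphi_N(y).$$
Directly from the definitions,
$$2\operatorname{Sym}\mathcal C_1(f_{12}P_3)=A_N\omega_2+\omega_2A_N^{\mathsf T},$$
$$\mathcal C_2(f_{12}P_4)=\int\overline{Q(x)}\,\omega_3(x,\cdot)\,dx+\omega_2\overline K_N\omega_2.$$

Next, (21) gives
$$Z_2-i\partial_t\omega_2=K_\ell+(-\Delta-i\partial_t)r+O_{L^2}(\ell^{1/2}).$$
The errors here are as follows.

* The terms containing $r$ together with $g$, $\nabla g$ or $N^{-1}U_\ell$ are $\preceq N^{-1/2}$.
* The terms containing $\psi\otimes\psi$ together with $g$ or $\nabla g$ are $O(\ell^{1/2})$. This follows from (3), since $(\nabla_1-\nabla_2)\psi\otimes\psi$ vanishes on the diagonal.
* By (6) and Taylor expansion about the midpoint,
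$$\|b_N(U_\ell)_{12}\,\varphi_N\otimes\varphi_N-K_\ell\|_2\lesssim\ell^{-3/2}N^{-\nu}+\||x|^2U_\ell\|_2\lesssim\ell^{1/2}.$$

Using equation (7) for $r$, we obtain
$$R_2=\big(A_N\omega_2+\omega_2A_N^{\mathsf T}+\omega_2\overline K_N\omega_2\big)-\big(A_0r+rA_0+r\overline K_\ell r\big)+O_{L^2}(\ell^{1/2}).$$
The operators $A_N-A_0$, $K_N-K_0$ and $K_\ell-K_0$ are uniformly bounded on $L^2$, and are $O(\ell)$ from $H^1$ to $L^2$. They are therefore $O(\ell^{1/4})$ from $H^{1/4}$ to $L^2$. By Lemma 4 and (16), both brackets lie within $O(\ell^{1/4})$ of $A_0k+kA_0+k\overline K_0k$. This proves Proposition 7. ∎

## 5. The difference inequality

Let $\Gamma=\exp(S(k))\Omega$.

**Lemma 8.** *There is $\varrho<1$ such that $\|\Gamma^{(n)}\|\lesssim\varrho^n$ for all $n$, and*
$$\|\xi^{(n)}\|\lesssim\varrho^n,\qquad\|\xi^{(n)}-\Gamma^{(n)}\|\lesssim\ell^{1/4}\varrho^n\qquad(n\le M+2).$$

*Proof.* We estimate pair creation by splitting the two creation operators, as in [14]. For $\eta$ with $n-2$ particles and $\eta'$ with $n$ particles,
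$$\begin{aligned}|\langle\eta',2S(k)\eta\rangle|&\le\int\|a_x\eta'\|\,\|a^*(k(x,\cdot))\eta\|\,dx\\&\le\sqrt n\,\big(\theta^2n+\|k\|_2^2\big)^{1/2}\|\eta'\|\|\eta\|.\end{aligned}$$
For a kernel $F$ of $j$ variables, $S(F)$ maps sector $n-j$ to sector $n$ with norm at most $n^{j/2}\|F\|_2$.

The definition of $\xi$ gives the recursion
$$n\xi^{(n)}=\sum_{j=2}^5jS(\omega_j)\xi^{(n-j)}.$$
Put $p_n=\|\xi^{(n)}\|$, with $p_0=1$ and $p_n=0$ for $n<0$. By (15) and (16), for $1\le n\le M+2$,
$$p_n\le(\theta^2+C/n)^{1/2}\,p_{n-2}+C\ell^{1/4}\sum_{j=2}^5p_{n-j}.\tag{23}$$
Choose $\theta<\theta'<\varrho^2<1$. The first coefficient is at most $\theta'$ for $n\ge n_0$, where $n_0$ is independent of $N$. For large $N$, induction gives $p_n\lesssim\varrho^n$.

The norms $\|\Gamma^{(n)}\|$ satisfy (23) for all $n$, without the last term. Subtracting the two recursions shows that $d_n=\|\xi^{(n)}-\Gamma^{(n)}\|$ satisfies
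$$d_n\le(\theta^2+C/n)^{1/2}d_{n-2}+C\ell^{1/4}\varrho^n,\qquad d_0=d_1=0.$$
Another induction finishes the proof. ∎

Put $\mathbf 1_M=\mathbf 1(\mathcal N\le M)$ and $\xi_M=\mathbf 1_M\xi$. By (12),
$$(\mathcal L-i\partial_t-R_0)\xi_M=\mathbf 1_M\sum_{n=1}^{10}S(R_n)\xi+[\mathcal L,\mathbf 1_M]\xi.$$
The terms of $\mathcal L$ that change $\mathcal N$ change it by at most two. They have norm at most $N^C$ on $\{\mathcal N\le M+2\}$. So the commutator involves only $\xi^{(n)}$ with $|n-M|\le2$, and its norm is $\lesssim N^C\varrho^M$. This is smaller than every power of $1/N$. Proposition 7 and Lemma 8 now give
$$(\mathcal L-i\partial_t-R_0)\xi_M=\mathbf 1_MS(D)\xi+O_{\mathcal F}(\ell^{1/4}).\tag{24}$$
The error is supported in $\{\mathcal N\le M+2\}$.

## 6. Projection onto $N$ particles

Define $c_0=1$, $c_1=0$ and $c_{m+1}=-\sqrt{m/(m+1)}\,c_{m-1}$. For normalized $\varphi$, set
$$J_\varphi\Big(\sum_m\varphi^{\otimes m}\otimes\eta_m\Big)=\sum_mc_m\eta_m,\qquad\eta_m\in\mathcal F(\varphi^\perp).$$
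Since $|c_m|\le1$, we have $\|J_\varphi\eta\|\lesssim\|(\mathcal N+1)\eta\|$. We also have
$$\|(J_\varphi-J_{\varphi'})\mathbf 1_M\|\lesssim M^2\|\varphi-\varphi'\|_2.$$
To see this, conjugate by the second quantization of a unitary that maps $\varphi$ to $\varphi'$ and lies within $C\|\varphi-\varphi'\|_2$ of the identity.

The $c_m$ are the coefficients of the one-mode series $e^{-a^{*2}/2}\Omega$. For $|z|<1$, the one-mode Gaussian identity reads
$$\langle e^{-a^{*2}/2}\Omega,\ e^{za^{*2}/2+ya^*}\Omega\rangle=(1+z)^{-1/2}e^{-y^2/(2(1+z))}.$$
Take $z=\langle\varphi\otimes\varphi,k\rangle$ and $q=1-|\varphi\rangle\langle\varphi|$. We obtain
$$J_\varphi\Gamma=(1+z)^{-1/2}e^{S(\widetilde k)}\Omega,\qquad\widetilde k=(q\otimes q)\Big(k-\frac{k\overline\varphi\otimes k\overline\varphi}{1+z}\Big).\tag{25}$$
In particular, $2^{-1/2}\le\|J_\varphi\Gamma\|\lesssim1$.

Let $\pi_{n,m}=\langle\varphi_N^{\otimes n},W\varphi_N^{\otimes m}\rangle$, so that $\pi_{n,0}^2=e^{-N}N^n/n!$. The identity
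$$W^*\mathcal NW-N=\mathcal N+\sqrt N\big(a(\varphi_N)+a^*(\varphi_N)\big)$$
gives
$$\sqrt{m+1}\,\pi_{n,m+1}=-\sqrt m\,\pi_{n,m-1}+\frac{n-N-m}{\sqrt N}\,\pi_{n,m}.$$
For $0\le N-n\le2M$ we have $\pi_{n,0}/\pi_{N,0}=1+O(M^2/N)$. Induction then gives
$$\pi_{n,m}/\pi_{N,0}=c_m+O(M^2N^{-1/2})\qquad(m\le2M).$$

Let $\Pi_n$ project onto $n$ particles, and define
$$\mathcal J=\pi_{N,0}^{-1}\Pi_NW,\qquad\mathcal J'=\pi_{N,0}^{-1}\Pi_{N-1}W.$$
The operator $W$ acts only on $\mathcal F(\mathbb C\varphi_N)$. Hence, on $\{\mathcal N\le M+2\}$,
$$\|\mathcal J\|+\|\mathcal J'\|\lesssim M,\qquad\|\mathcal U_{\varphi_N}\mathcal J-J_{\varphi_N}\|\lesssim M^3N^{-1/2}.\tag{26}$$
Set
$$\widetilde\Psi=\mathcal J\xi_M,\qquad\mathcal R=(H_N-i\partial_t-R_0)\widetilde\Psi,\qquad\mathcal T=\mathcal K+N.$$
Let $q_1$ denote $1-|\varphi_t\rangle\langle\varphi_t|$ acting on the first particle.

**Proposition 9.** *For admissible $\varepsilon$, the following hold.*

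1. *$\|\widetilde\Psi(0)-\varphi_{N,0}^{\otimes N}\|+\|\mathcal U_{\varphi_N}\widetilde\Psi-J_\varphi\Gamma\|+\|q_1\widetilde\Psi\|\lesssim\ell^{1/5}$, and $\|\widetilde\Psi\|\ge1/2$.*
2. *If $\varepsilon=0$, then $\|\mathcal R\|\lesssim\ell^{1/5}$.*
3. *In all cases,*
$$\|\mathcal T^{-1/2}\mathcal R\|\lesssim N^{-1/2}\ell^{1/5},\qquad\|\mathcal T^{1/2}\widetilde\Psi\|\lesssim M\sqrt N,\qquad\|\mathcal R\|+\|\mathcal T\widetilde\Psi\|\le N^C.$$

*Proof.* At time zero, $\Gamma=\Omega$ and $\mathcal J\Omega=\varphi_{N,0}^{\otimes N}$. So Lemma 8, (6), (25) and (26) give the first two bounds in part 1 and the lower bound. The vector $\widetilde\Psi$ has at most $M$ particles orthogonal to $\varphi_N$. Thus $\|q_1\widetilde\Psi\|\lesssim(M/N)^{1/2}+N^{-\nu}$.

Since $\mathbb H$ commutes with $\Pi_N$, the vector $\mathcal R$ is $\mathcal J$ applied to (24). This proves part 2.

For part 3, we have $\nabla a_x\xi=\sum_{n\ge2}S(\nabla_x\omega_n(x,\cdot))\xi$. Then (15), (16) and Lemma 8 give $\|\mathcal K^{1/2}\xi_M\|\lesssim\sqrt N$. For an $N$-particle vector $\Theta$, the Weyl relations give
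$$\nabla a_x\mathcal J\xi_M=\mathcal J'(\nabla a_x+\nabla\psi(x))\xi_M,$$
$$\nabla a_x\mathcal J^*\Theta=\mathcal J'^*\nabla a_x\Theta-\nabla\psi(x)\mathcal J^*\Theta.$$
By (26), the first identity bounds $\|\mathcal T^{1/2}\widetilde\Psi\|$ as claimed. The second gives
$$\|\mathcal K^{1/2}\mathbf 1_M\mathcal J^*\Theta\|\lesssim M\|\mathcal T^{1/2}\Theta\|.$$

Now write $D=\operatorname{div}F+D'$ with $F=-i\varepsilon(\nabla u)\psi^{\otimes3}$. Admissibility gives $\|F\|_2+\|D'\|_2\lesssim N^{-1/2-1/400}$. Integrating by parts and using Lemma 8,
$$|\langle\Theta,\mathcal J\mathbf 1_MS(\operatorname{div}F)\xi\rangle|\lesssim\|F\|_2\,\|\mathcal K^{1/2}\mathbf 1_M\mathcal J^*\Theta\|\lesssim M\|F\|_2\|\mathcal T^{1/2}\Theta\|.$$
For the rest of (24), use $\mathcal T\ge N$. This bounds $\mathcal T^{-1/2}\mathcal R$.

The polynomial bounds follow from $\|\omega_n\|_{H^2}+\|D\|_2\le N^C$, from $\mathcal K\xi=\sum_{n\ge2}S(-\Delta\omega_n)\xi$, and from the Weyl relations. ∎

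## 7. Proofs of the main results

Put $c(t)=\exp(-i\int_0^tR_0)$ and $c_*=\sup_t|c(t)|\ge1$. Then
$$(H_N-i\partial_t)(c\widetilde\Psi)=c\mathcal R.$$
We use the standard inequality
$$\operatorname{Tr}\big|\gamma_N(t)-|\varphi_t\rangle\langle\varphi_t|\big|\le2\|q_1\Psi_N(t)\|.\tag{27}$$

### Proof of Theorem 1

Take $\varepsilon=0$, as Lemma 6 allows. Duhamel's formula and Proposition 9 give
$$\sup_t\|\Psi_N(t)-c(t)\widetilde\Psi(t)\|\lesssim c_*\ell^{1/5}.$$
Since $\|\Psi_N\|=1$ and $\|\widetilde\Psi\|\ge1/2$, this forces $c_*\le3$. Therefore
$$\|q_1\Psi_N(t)\|+\|\mathcal U_{\varphi_N}\Psi_N(t)-c(t)J_\varphi\Gamma\|\lesssim\ell^{1/5}.$$
In particular, $|c(t)|\,\|J_\varphi\Gamma\|=1+O(\ell^{1/5})$. Both assertions follow, with $\alpha=\delta/5$ and $e^{i\vartheta_N}=c/|c|$. ∎

### Proof of Theorem 2

When $\varepsilon>0$, the residual is small only in the weaker norm of Proposition 9(3). Averaging over the mass makes this sufficient.

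**Lemma 10.** *Let $\mathcal T\ge1$ be self-adjoint, and let $\mathcal W$ be bounded and self-adjoint. For a square-integrable vector-valued function $F$ on $[t_0,t_1]$,*
$$\int_{\mathbb R}\Big\|\int_{t_0}^{t_1}e^{it(\mu\mathcal T+\mathcal W)}F(t)\,dt\Big\|^2d\mu\le2\pi\int_{t_0}^{t_1}\|\mathcal T^{-1/2}F(t)\|^2\,dt.$$

*Proof.* We may assume that $\mathcal T$ is bounded. The general case follows by using $\min(\mathcal T,n)$, strong convergence of the unitary groups, and Fatou's lemma. Write $m^2=\int\|\mathcal T^{-1/2}F\|^2dt$.

For $\operatorname{Im}\mu\le0$, solve $i\partial_ty=(\mu\mathcal T+\mathcal W)y+F$ with $y(t_0)=0$. Differentiating $\|y\|^2$ gives
$$p(\mu):=2\operatorname{Im}\int\langle y,F\rangle\,dt=\|y(t_1)\|^2+2|\operatorname{Im}\mu|\int\|\mathcal T^{1/2}y\|^2dt.$$
By Cauchy–Schwarz, $0\le p(\mu)\le2m^2/|\operatorname{Im}\mu|$.

The function $p$ is harmonic. It is bounded and continuous on the closed lower half-plane, because the evolution is contractive there. Poisson's formula at $-iL$ gives
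$$\frac1\pi\int_{\mathbb R}\frac{L^2}{\mu^2+L^2}\,p(\mu)\,d\mu=Lp(-iL)\le2m^2.$$
Let $L\to\infty$. For real $\mu$, $p(\mu)=\|y(t_1)\|^2$ is the integrand in the lemma. ∎

We need a maximal version. Suppose $\|F(t)\|\le N^C$ and $\|\mathcal T^{-1/2}F(t)\|\le m$ on a fixed time interval. Then, for $d>0$,
$$\frac1{2d}\int_{1-d}^{1+d}\sup_t\Big\|\int_0^te^{it'(\mu\mathcal T+\mathcal W)}F(t')\,dt'\Big\|^2d\mu\lesssim\frac{Mm^2}d+N^{-2}.\tag{28}$$
This is the Rademacher–Menshov argument. Use $O(\log N)$ dyadic generations, with smallest intervals of length at most $N^{-C-1}$. Each $[0,t]$ is a union of at most one interval from each generation and a remainder contributing at most $N^{-1}$. Apply Cauchy–Schwarz over the generations, and sum Lemma 10 over the intervals in each.

By continuous dependence for (1), the assumptions of Theorem 2 hold on a compact neighbourhood $\mathcal I^+$ of $\mathcal I$, up to some time $T^+>T$. All previous estimates are uniform there.

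Let $\lambda_0\in\mathcal I^+$ be such that $\varepsilon=N^{-1/60}$ is admissible, and construct $c\widetilde\Psi$ for $\lambda_0V$. Put
$$H(\mu)=H_N^{\lambda_0}+(\mu-1)\mathcal T=\mu H_N^{\lambda_0/\mu}+(\mu-1)N.$$
This has the form required by Lemma 10, and
$$(H(\mu)-i\partial_t)(c\widetilde\Psi)=c\mathcal R+(\mu-1)\,c\,\mathcal T\widetilde\Psi.$$
Take $d=\ell^{1/5}/N$. Apply (28) separately to $c\mathcal R/c_*$ and $d\,c\,\mathcal T\widetilde\Psi/c_*$, which do not depend on $\mu$. Proposition 9 and Duhamel's formula give
$$\frac1{2d}\int_{1-d}^{1+d}\sup_{t\le T^+}\|e^{-itH(\mu)}\Psi_{N,0}-c\widetilde\Psi\|^2d\mu\lesssim c_*^2M^3\ell^{1/5}\lesssim c_*^2\ell^{1/6}.$$
For at least one $\mu$, the integrand obeys this bound. Unitarity again forces $c_*\le3$.

Define $\mathcal D_N(\lambda)=\sup_{t\le T}\|q_1^\lambda\Psi_N^\lambda(t)\|\le1$ for $\lambda\in\mathcal I$, and $\mathcal D_N=0$ elsewhere. Up to a phase, $e^{-itH(\mu)}\Psi_{N,0}$ equals $\Psi_N^{\lambda_0/\mu}(\mu t)$. Gronwall's inequality gives
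$$\|\varphi_{\mu t}^{\lambda_0/\mu}-\varphi_t^{\lambda_0}\|_2\lesssim d$$
when $\lambda_0/\mu\in\mathcal I$ and $\mu t\le T$. Hence
$$\frac1{2d}\int_{1-d}^{1+d}\mathcal D_N(\lambda_0/\mu)\,d\mu\lesssim\ell^{1/12}.$$
By Lemma 6, this holds for all $\lambda_0\in\mathcal I^+$ outside a set of measure $O(N^{-1/200})$. Integrate over $\lambda_0$ and use $\mu\mathcal I\subset\mathcal I^+$. This yields
$$\int_{\mathcal I}\mathcal D_N(\lambda)\,d\lambda\lesssim\ell^{1/12}+N^{-1/200}.$$
Inequality (27) completes the proof. ∎

### Proof of Corollary 3

For $\eta\in H^6$ orthogonal to $\varphi_0$,
$$\mathcal U_{\varphi_0}\big(\varphi_0+N^{-1/2}\eta\big)^{\otimes N}=\bigoplus_{n\le N}\binom Nn^{1/2}N^{-n/2}\eta^{\otimes n}\longrightarrow e^{a^*(\eta)}\Omega.$$
These tensor powers are bounded multiples of product data. Their limits span a dense subspace of $\mathcal F(\varphi_0^\perp)$.

Fix $\epsilon>0$. By relative compactness, there is a finite list of such $\eta$ with the following property. For all large $N$, $\Psi_{N,0}$ lies within $\epsilon$ of a linear combination of the corresponding tensor powers, with coefficients bounded in $N$.

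The map $\Psi\mapsto\sup_t\|q_1e^{-itH_N}\Psi\|$ is a seminorm bounded by $\|\Psi\|$. By the proof of Theorem 1, it tends to zero on each of these tensor powers. In the setting of Theorem 2, the same holds for its average over $\mathcal I$. Let $N\to\infty$ and then $\epsilon\to0$, and apply (27). ∎
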